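\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\te}{Teichm\"uller}
\newcommand{\D}{\mathbb{D}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Hh}{\widehat{H}}
\newcommand{\pe}{\partial_e}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}

\title[Royden's theorem for asymptotic Teichm\"uller spaces]{Royden's theorem for asymptotic Teichm\"uller spaces is independent of ZFC}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the biholomorphic maps between the asymptotic \te\ spaces of hyperbolic Riemann surfaces. Assume that all self-homeomorphisms of $\beta\N\setminus\N$ are trivial, which is consistent with ZFC. We show that every automorphism of $AT(X)$ then comes from a quasiconformal map defined near infinity if and only if the lengths of the closed geodesics on $X$ are bounded away from zero. Under the continuum hypothesis, we show that this fails for every infinite cyclic cover of a closed surface. We also give two explicit covers of a surface of genus two for which ZFC cannot decide whether their asymptotic \te\ spaces are biholomorphic. These results rest on a theorem of ZFC that describes biholomorphic maps through the geometric limits of the surfaces at infinity.
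\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a hyperbolic Riemann surface, with \te\ space $T(X)$ and asymptotic \te\ space $AT(X)$. The second space was introduced by Gardiner and Sullivan \cite{GS} for the unit disk $\D$ and by Earle, Gardiner and Lakic \cite{EGL1,EGL2} in general. It is a complex Banach manifold that records the deformations of $X$ near infinity. A theorem of Royden \cite{Ro}, extended to surfaces of infinite type by Earle and Gardiner \cite{EG}, Lakic \cite{La} and Markovic \cite{Ma}, says that apart from a few finite dimensional exceptions, every biholomorphic map $T(X)\to T(Y)$ is induced by a quasiconformal homeomorphism $X\to Y$.

In this paper we ask whether the same holds for asymptotic \te\ spaces. Fujikawa \cite{Fu} studied the biholomorphic maps between these spaces that come from maps of the surfaces, and Miyachi \cite{Mi} studied their invariant distances. Fletcher \cite{Fl} proved that all of the nontrivial ones are locally bi-Lipschitz equivalent. We show that the answer depends on the axioms of set theory. Some definitions are needed to state this.

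Let $M(X)$ be the open unit ball of the bounded Beltrami differentials on $X$. Two quasiconformal maps $f_1,f_2$ on $X$ give the same point of $AT(X)$ if $f_2\circ f_1^{-1}$ is homotopic, relative to the ideal boundary, to a map whose complex dilatation vanishes at infinity. We write $[\mu]$ for the point given by $\mu\in M(X)$, and we call $0=[0]$ the base point.

Let $\overline X$ be $X$ with its punctures filled in. A {\em neighborhood of infinity} is the complement in $X$ of a compact subset of $\overline X$. A {\em quasiconformal map at infinity} from $X$ to $Y$ is a quasiconformal homeomorphism $f$ between neighborhoods of infinity such that $f(x)\to\infty$ in $\overline Y$ if and only if $x\to\infty$ in $\overline X$. For $\mu\in M(X)$, let $f_*\mu\in M(Y)$ be the coefficient of the conformal structure transported by $f$, extended by zero. A biholomorphic map $\Phi:AT(X)\to AT(Y)$ is {\em geometric} if, for some such $f$,
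$$\Phi([\mu])=[f_*\mu]\quad\text{for all }\mu\in M(X).$$
We say that $X$ {\em has short geodesics} if the infimum of the lengths of its closed geodesics is zero. A surface without short geodesics may have cusps, ideal boundary and arbitrarily large embedded disks.

For a countable set $N$, let $N^*=\beta N\setminus N$ be the space of free ultrafilters on $N$. Consider the following statement.

\smallskip
\noindent{\bf (T)} {\em Every homeomorphism of $\N^*$ onto itself is induced by a bijection between two cofinite subsets of $\N$.}
\smallskip

\noindent Rudin \cite{Ru} showed that the continuum hypothesis (CH) refutes (T), and Shelah \cite{Sh} showed that (T) is consistent with ZFC. It also follows from standard forcing axioms \cite{SS,Ve}. Our first goal is to decide, under (T), for which surfaces Royden's theorem holds.

\begin{theorem}\label{rigid}
{\rm (a)} Assume {\rm (T)}. If neither $X$ nor $Y$ has short geodesics, then every biholomorphic map $AT(X)\to AT(Y)$ is geometric.

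{\rm (b)} If $X$ has short geodesics, then $AT(X)$ has a biholomorphic automorphism that is not geometric. This part is proved in ZFC.
\end{theorem}

Our second goal is to show that (a) cannot be proved in ZFC. Fix a closed surface $S$ of genus two and an epimorphism from $\pi_1(S)$ onto the free group $\langle a,b\rangle$. Given positive integers $L_n$, let
$$I_n=\{(n,1),\dots,(n,L_n)\},\qquad V=\Z\sqcup\bigsqcup_{n\ge1}I_n .$$
Let $a$ act on $\Z$ by $j\mapsto j+1$, and let $b$ act by the cycles
$$n!\mapsto(n,1)\mapsto(n,2)\mapsto\cdots\mapsto(n,L_n)\mapsto n!,$$
each generator fixing the remaining points. This action defines a connected cover of $S$. We call it $X_1$ when $L_n=n!$ and $X_2$ when $L_n=(2n)!$.

\begin{theorem}\label{flexible}
Assume {\rm CH}.

{\rm (a)} If $X$ is an infinite cyclic cover of a closed hyperbolic surface, then $AT(X)$ has $2^{2^{\aleph_0}}$ biholomorphic automorphisms, of which at most $2^{\aleph_0}$ are geometric.

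{\rm (b)} The spaces $AT(X_1)$ and $AT(X_2)$ are biholomorphic, although there is no quasiconformal map at infinity from $X_1$ to $X_2$.
\end{theorem}

The non-existence statement in (b) is proved in ZFC, and covers of closed surfaces have no short geodesics. The two theorems therefore give the following.

\begin{corollary}
If {\rm ZFC} is consistent, then it can neither prove nor refute either of these statements:
\begin{enumerate}
\item Every biholomorphic automorphism of $AT(X)$ is geometric, where $X$ is an infinite cyclic cover of $S$.
\item The spaces $AT(X_1)$ and $AT(X_2)$ are biholomorphic.
\end{enumerate}
\end{corollary}

Fan and Hu \cite{FH} compare points of $AT(\D)$ by rescaling along sequences of disks that tend to the boundary and taking limits. Our method is to collect all limits of this kind in one space. To a surface $X$ without short geodesics we attach a locally compact space $\pe X$ with an action of $G=\mathrm{Aut}(\D)$. Its orbits are the unit tangent bundles of the geometric limits of $X$ at infinity. An {\em isomorphism} $\theta:\pe X\to\pe Y$ is a $G$-equivariant homeomorphism. The following theorem needs no extra axiom.

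\begin{theorem}\label{structure}
Suppose that neither $X$ nor $Y$ has short geodesics. Each isomorphism $\theta:\pe X\to\pe Y$ induces a biholomorphic map $\theta_*:AT(X)\to AT(Y)$ that preserves base points. Every biholomorphic map that preserves base points equals $\theta_*$ for a unique $\theta$.
\end{theorem}

The closest earlier results of this shape concern operator algebras. The Calkin algebra has outer automorphisms under CH \cite{PW} and none under a forcing axiom \cite{Fa}, and related results hold in coarse geometry \cite{BFV}. The space $\pe X$ is the circle bundle of a Riemann surface lamination in the sense of Sullivan \cite{Su}. We apply Markovic's theorem to each of its leaves. Nontrivial symmetries of the shift on $\N^*$ were constructed under CH by Brian \cite{Br}. For Theorem \ref{flexible}, the standard back-and-forth method for reduced products is enough; compare Ghasemi \cite{Gh}.

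Here is the plan. The second section introduces $\pe X$. In the third, we describe $AT(X)$ through limits at infinity, and in the fourth we determine the linear isometries between tangent spaces. Theorem \ref{structure} is proved in the fifth section, and Theorems \ref{rigid} and \ref{flexible} in the last two.

\section{Limit surfaces at the infinity of a Riemann surface}

For $g\in G$ put $|g|=d(0,g(0))$, where $d$ is the hyperbolic distance. Let $G_R=\{|g|\le R\}$, and let $D_R$ be the hyperbolic disk of radius $R$ about $0$. A {\em frame} of $X$ is a holomorphic universal covering $p:\D\to X$. Its base point is $p(0)$ and its deck group is $\Gamma_p$. The group $G$ acts on the space $\F(X)$ of frames by $pg=p\circ g$, so that $\F(X)\cong\Gamma_p\backslash G$. A left invariant Riemannian metric on $G$ gives a distance on $\F(X)$.

We regard a Beltrami differential $\mu$ as the function $\mu(p)=(p^*\mu)(0)$ on $\F(X)$. Let $H(X)$ be the space of bounded Beltrami differentials whose lifts to $\D$ have the form $(1-|z|^2)^2\overline{\varphi(z)}$ with $\varphi$ holomorphic. Let $A(X)$ be the space of integrable holomorphic quadratic differentials, whose dual is $H(X)$. With a suitable Haar measure, put
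\begin{equation}\label{P}
Pu(p)=\int_Gu(pg)\,k(g)\,dg,\qquad k(g)=\frac3\pi\,g'(0)^2 .
\end{equation}
Then $k\in L^1(G)$, and on Beltrami differentials $P$ is the Bergman projection onto $H(X)$. For a general bounded function $u$ we have $Pu=Pu^\flat$, where
$$u^\flat(p)=\frac1{2\pi}\int_0^{2\pi}u(p\rho_t)e^{2it}\,dt,\qquad \rho_t(z)=e^{it}z,$$
is a Beltrami differential with $\|u^\flat\|_\infty\le\|u\|_\infty$.

We use the following known results.

\smallskip
\noindent{\bf (A)} (See \cite{Le}.) The Bers map can be written as a holomorphic map $\B:M(X)\to H(X)$ that commutes with lifting to $\D$, is the identity on $M(X)\cap H(X)$, and has derivative $P$ at $0$. We identify $T(X)$ with its image. Thus $T(\D)$ consists of the differentials $-\frac12(1-|z|^2)^2\overline{S_F}$, where $S_F$ is the Schwarzian of a univalent $F$ on $\D$ that extends quasiconformally to the sphere. Moreover, $T(X)=\{v\in H(X):p^*v\in T(\D)\}$ \cite{DE}.

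Let $T_K\subset T(\D)$ be the part where the extension can be chosen $K$-quasiconformal. It is $G$-invariant and compact for locally uniform convergence. A norm neighborhood of $T_K$ of some fixed radius lies in some $T_{K'}$. By Gehring's theorem \cite{Ge}, $T(\D)$ is the interior of the set of differentials coming from univalent functions. Finally, if $\mu_i,\nu_i\in M(\D)$ have norms bounded away from $1$, then
\begin{equation}\label{cont}
\mu_i-\nu_i\to0\quad\Longrightarrow\quad\B(\mu_i)-\B(\nu_i)\to0,
\end{equation}
both limits being locally uniform.

\smallskip
\noindent{\bf (B)} (\cite{EGL1,EMS}.) Let $H_0(X)\subset H(X)$ consist of the differentials that vanish at infinity, and let $\Hh(X)=H(X)/H_0(X)$. The Bers map identifies $AT(X)$ biholomorphically with the image of $T(X)$ in $\Hh(X)$, which is a bounded domain. A quasiconformal homeomorphism $f:X\to Y$ induces a biholomorphic map $f_*:AT(X)\to AT(Y)$.

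\smallskip
\noindent{\bf (C)} (\cite{EKK}.) A holomorphic map $(\D,0)\to(T(X),0)$ lifts to a holomorphic map $(\D,0)\to(M(X),0)$.

\smallskip
\noindent{\bf (D)} (\cite{EG,Ma}; see also \cite{FM}.) Let $Z$ and $Z'$ be hyperbolic surfaces of infinite area.
\begin{enumerate}
\item[(D1)] Every complex linear isometry of $A(Z')$ onto $A(Z)$ has the form $c\,\alpha^*$, where $|c|=1$ and $\alpha:Z\to Z'$ is a conformal homeomorphism.
\item[(D2)] Every biholomorphic map $T(Z)\to T(Z')$ is induced by a quasiconformal homeomorphism.
\item[(D3)] Given two distinct points of $Z$, some element of $A(Z)$ vanishes at the first and not at the second.
\end{enumerate}

We give $\Hh(X)$ the quotient \te\ norm
$$\|v\|=\inf\{\|\mu\|_\infty: P\mu\text{ represents }v\}.$$

Let $\U(X)$ be the algebra of bounded uniformly continuous functions on $\F(X)$. It contains $H(X)$. Its spectrum is a compactification of $\F(X)$, and we denote the remainder by $\partial X$. Thus $C(\partial X)=\U(X)/C_0(\F(X))$. The group $G$ acts continuously on $\partial X$, so \eqref{P} defines $P$ on $C(\partial X)$.

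For $\xi\in\partial X$ and $v\in H(X)$, the lifts $p^*v$ converge locally uniformly as $p\to\xi$. The limit $v_\xi\in H(\D)$ is the function $g\mapsto v(\xi g)$, and it depends only on the class of $v$ in $\Hh(X)$.

\begin{lemma}\label{norm}
Restriction to $\partial X$ identifies $\Hh(X)$ with $P\,C(\partial X)$, and
$$\|v\|=\inf\{\|u\|_\infty:u\in C(\partial X),\ Pu=v\}.$$
\end{lemma}

\begin{proof}
Restriction commutes with $P$, and its kernel on $H(X)$ is $H_0(X)$. Every $u\in C(\partial X)$ extends to $\U(X)$ with the same norm. This gives the first assertion and the inequality $\le$.

Conversely, let $P\mu$ represent $v$, and let $\mu_j\in\U(X)$ be the right convolutions of $\mu$ with an approximate identity. Then $\|\mu_j\|_\infty\le\|\mu\|_\infty$, and $\|P\mu_j-P\mu\|_\infty\to0$ because $k\in L^1(G)$. Take $u=\mu_j+P\mu-P\mu_j$.
\end{proof}

For the rest of this section, assume that $X$ has no short geodesics. Let $\iota(p)$ be the minimum of $1$ and the injectivity radius at $p(0)$. Then $\iota\in\U(X)$, and
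$$\pe X=\{\xi\in\partial X:\iota(\xi)>0\}$$
is open and $G$-invariant. A set of frames is {\em $R$-separated} if the base points of distinct members are at distance at least $R$. A {\em transversal} is an infinite $1$-separated set $N$ with $\inf_N\iota>0$. Every bounded function on $N$ extends to $\U(X)$, so the set of limit points of $N$ in $\partial X$ is $N^*$.

\begin{lemma}\label{boxes}
{\rm (a)} If $\xi\notin\pe X$, then $v_\xi=0$ for all $v\in\Hh(X)$.

{\rm (b)} Let $N$ be a transversal, and let $B\subset G_1$ be an open ball about the identity whose radius is small in terms of $\inf_N\iota$. Then $(\omega,g)\mapsto\omega g$ is a homeomorphism from $N^*\times B$ onto an open set $N^*B\subset\pe X$, called a box. For any $R$ and any small $B$, a compact subset of $\pe X$ is covered by finitely many boxes with $R$-separated transversals.

{\rm (c)} If $N$ is $(2R+1)$-separated, the sets $\omega G_R$, $\omega\in N^*$, are disjoint.

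{\rm (d)} The stabilizer $\Gamma_\xi$ of $\xi\in\pe X$ is discrete and torsion free. If $\xi=\omega\in N^*$, it is the geometric limit of the groups $\Gamma_p$ along $\omega$. The limit surface $X_\xi=\D/\Gamma_\xi$ has infinite area.
\end{lemma}

\begin{proof}
(a) Frames that converge to $\xi$ go arbitrarily deep into cusps. Hence $v_\xi$ is invariant under a one-parameter parabolic group, and no nonzero element of $H(\D)$ has this property.

(b) The map $(p,g)\mapsto pg$ is a uniform embedding of $N\times\overline B$. The bounded uniformly continuous functions on $N\times\overline B$ form $C(\beta N\times\overline B)$, and they extend to $\U(X)$. This gives the embedding. The image is open because it is the set where the function $pg\mapsto\operatorname{dist}(g,\partial B)$, extended by zero, is positive.

For the covering, take a maximal set of frames in $\{\iota\ge\eps\}$ at mutual distances at least $\delta$, where $\delta$ is less than the radius of $B$. By a volume count, each of these frames has boundedly many others whose base points are within distance $R$. So the set is a finite union of $R$-separated sets.

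(c) If $N'\in\omega\setminus\omega'$, the truncated distance from $p(0)$ to the base points of $N'$ separates $\omega G_R$ from $\omega'G_R$.

(d) By (b), each orbit contains a point $\omega$ of some $N^*$, and $\omega$ contains sets $N'$ that are as separated as we like. Evaluating the truncated distance to $N'$ shows that $\omega g=\omega$ if and only if $\operatorname{dist}(pg,p)\to0$ along $\omega$. So $\Gamma_\omega$ is the geometric limit. It is discrete and torsion free because the injectivity radius is bounded below on balls of any fixed radius about the points $p(0)$.

Finally, the complement of small cusp neighborhoods in $X$ is connected and has injectivity radius bounded below. Since $p(0)\to\infty$, the ball of radius $R$ about $p(0)$ eventually contains at least $cR$ disjoint embedded disks of a fixed radius, with $c$ independent of $R$. Thus $X_\omega$ has infinite area.
\end{proof}

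We identify the orbit $\xi G$ with $\F(X_\xi)$. By (a), the elements of $\Hh(X)$ are exactly the functions $v\in C_0(\pe X)$ with $Pv=v$. An isomorphism $\theta:\pe X\to\pe Y$ therefore gives a bounded linear isomorphism
\begin{equation}\label{theta}
\theta_*:\Hh(X)\to\Hh(Y),\qquad\theta_*v=v\circ\theta^{-1}.
\end{equation}

\section{A local criterion for quasidisks and a description of $AT(X)$}

In this section $X$ is an arbitrary hyperbolic surface. The first lemma is a form of the familiar local-to-global principle for quasigeodesics, and we give a direct proof.

\begin{lemma}\label{local}
For each $K$ there are $R,\eps>0$ with the following property. Let $v\in H(\D)$. If for each $g\in G$ there is $w\in T_K$ with $|g^*v-w|\le\eps$ on $D_R$, then $v\in T(\D)$.
\end{lemma}

\begin{proof}
For a locally univalent meromorphic function $F$ on $\D$, put
$$W(z,z')=\frac{|F(z)-F(z')|}{\sqrt{\delta(z)\delta(z')}},\qquad\delta(z)=(1-|z|^2)|F'(z)|.$$
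This quantity is unchanged when $F$ is postcomposed with a M\"obius map, and it is natural under $G$. It vanishes exactly when $F(z)=F(z')$.

Suppose first that $F$ has a $K$-quasiconformal extension. Normalize by $F(0)=0$, $F'(0)=1$ and $F(\infty)=\infty$. These maps form a compact family. Let $z_\pm$ lie on opposite sides of $0$ on a diameter, with $L\le d(0,z_\pm)\le2L$. For large $L$ we have $|F(z_+)-F(z_-)|\ge c$ and $|F(z_\pm)|\le C$. By Koebe's theorem, $\delta(z_\pm)\to0$ uniformly as $L\to\infty$. So we can fix $L=L(K)$ such that
\begin{equation}\label{three}
W(z_-,z_+)\ge W(z_-,0)+W(0,z_+)
\end{equation}
holds even with the right side doubled.

Put $R=2L+1$. We use compactness and the continuous dependence of $F$ on its Schwarzian to choose $\eps$. Namely, if the differential of $F$ is within $2\eps$ on $D_R$ of an element of $T_K$, then $F$ is injective on $\overline{D_{2L}}$ and satisfies \eqref{three}.

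Now let the differential of $F$ be within $\eps$ of $v$ in the supremum norm. We claim that $F$ is univalent. It separates points at distance at most $2L$. Given two points farther apart, divide the segment between them by points $z_0,\dots,z_n$ into equal steps with length in $[L,2L]$. Put $y_j=W(z_0,z_j)$ and $a_j=W(z_{j-1},z_j)>0$. By \eqref{three} and Ptolemy's inequality,
$$(a_j+a_{j+1})y_j\le W(z_{j-1},z_{j+1})\,y_j\le a_jy_{j+1}+a_{j+1}y_{j-1}.$$
Hence $a_j(y_{j+1}-y_j)\ge a_{j+1}(y_j-y_{j-1})$. Since $y_1>y_0=0$, we get $y_n>0$, and the claim follows. Gehring's theorem now gives $v\in T(\D)$.
\end{proof}

Define
$$\Omega(X)=\{v\in\Hh(X):\text{ there is $K$ with }v_\xi\in T_K\text{ for all }\xi\in\partial X\}.$$
By (A), this set is open and contains $AT(X)$, and one $K$ serves for any compact subset of it.

\begin{lemma}\label{lift}
Let $Q$ be a compact metric space, and let $v:[0,1]\times Q\to H(X)$ be continuous. Suppose that $v(0,q)=0$ and that all $v(s,q)$ represent points of $\Omega(X)$. Then there is a continuous $\chi:X\to[0,1]$, equal to $1$ off a compact set, such that
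$$w(q)=P\big[x\mapsto v(\chi(x),q)(x)\big]$$
lies in $T(X)$ for all $q$. Moreover, $w(q)-v(1,q)\in H_0(X)$.
\end{lemma}

\begin{proof}
Choose one $K$ for the whole family, and take $R,\eps$ from Lemma \ref{local}. There is a compact set $X_0\subset X$ such that, if $p(0)\notin X_0$, each $p^*v(s,q)$ is within $\eps/2$ on $D_R$ of an element of $T_K$. Otherwise, a limit of counterexamples would give $v(s,q)_\xi\notin T_K$ for some $\xi,s,q$.

Put $\chi(x)=\min(1,\delta\,d(x,X_0))$. Let $\varpi$ be a bounded increasing modulus of continuity of $v$ in the first variable. For any frame $p$, with $s=\chi(p(0))$, formula \eqref{P} gives
$$|p^*w(q)-p^*v(s,q)|\le\int_G\varpi\big(\delta(R+|g|)\big)\,|k(g)|\,dg\quad\text{on }D_R.$$
This is less than $\eps/2$ if $\delta$ is small. If $p(0)\in X_0$, then $v(s,q)=0\in T_K$. In all cases, then, $p^*w(q)$ is within $\eps$ on $D_R$ of an element of $T_K$. Lemma \ref{local} and (A) give $w(q)\in T(X)$. The last assertion holds because $P$ maps compactly supported differentials into $H_0(X)$.
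\end{proof}

\begin{proposition}\label{component}
{\rm (a)} $AT(X)$ is the component of $\Omega(X)$ that contains $0$.

{\rm (b)} If $\Phi:AT(X)\to AT(Y)$ is biholomorphic and $\Phi(0)=0$, then $d\Phi_0:\Hh(X)\to\Hh(Y)$ is an isometry.
\end{proposition}

\begin{proof}
(a) Join $0$ to a point of the component by a polygonal path. Lift the path to $H(X)$ and apply Lemma \ref{lift}.

(b) It suffices to show that the set of derivatives $\varphi'(0)$ of holomorphic maps $\varphi:(\D,0)\to(AT(X),0)$ lies between the open and the closed unit ball. The maps $t\mapsto[t\mu]$ show that it contains the open ball.

Given $\varphi$, its Taylor coefficients are bounded. So they have bounded lifts $a_j\in H(X)$, $j\ge1$. Fix $r<1$ and apply Lemma \ref{lift} to $v(s,t)=\sum a_j(st)^j$, $|t|\le r$. We get a holomorphic map $w(t)=\sum P(\chi^ja_j)t^j$ from $\{|t|<r\}$ to $T(X)$ that lifts $\varphi$. By (C) and the Schwarz lemma, $\|\varphi'(0)\|\le1/r$. Let $r\to1$.
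\end{proof}

\section{Linear isometries between tangent spaces}

In this section and the next, no surface has short geodesics. Our aim here is the following result.

\begin{proposition}\label{linear}
Let $\Lambda:\Hh(X)\to\Hh(Y)$ be a surjective complex linear isometry. Then there are an isomorphism $\theta:\pe X\to\pe Y$ and a continuous $G$-invariant function $c$ on $\pe X$, with $|c|=1$, such that
\begin{equation}\label{form}
(\Lambda v)(\theta\xi)=c(\xi)\,v(\xi)\quad\text{for all }v\in\Hh(X),\ \xi\in\pe X .
\end{equation}
\end{proposition}

By Lemma \ref{norm}, the dual of $\Hh(X)$ is isometric to
$$\A(X)=\{m:m\text{ is a complex Radon measure on }\partial X,\ P^*m=m\}$$
with the total variation norm. Formula \eqref{P} also applies to bounded Borel functions, and it commutes with multiplication by the indicator of a $G$-invariant Borel set $W$. Thus
\begin{equation}\label{split}
\A(X)=\A_W\oplus_1\A_{\partial X\setminus W},
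\end{equation}
where $\A_W$ consists of the elements carried by $W$ and $\oplus_1$ means that norms add. By Lemma \ref{boxes}(a), every element of $\A(X)$ is carried by $\pe X$.

Evaluation at $\xi$ is represented by $\kappa_\xi=P^*\delta_\xi$, which is carried by the orbit $\xi G$. For $\xi\in\pe X$, the measures $\kappa_{\xi g}$ are the Bergman kernels of $X_\xi$. It follows that $\A_{\xi G}=A(X_\xi)$ isometrically. Indeed, a finite measure $m$ on $\F(X_\xi)$ with $P^*m=m$ is an integral of Bergman kernels, and conversely each $\phi\in A(X_\xi)$ defines the $P^*$-invariant measure $u\mapsto\int u^\flat\phi$.

\begin{lemma}\label{separate}
Let $\xi\in\pe X$, $\xi'\in\partial X$ and $c\ne0$. If $v_{\xi'}=c\,v_\xi$ for all $v\in\Hh(X)$, then $\xi'=\xi$ and $c=1$.
\end{lemma}

\begin{proof}
We have $\kappa_{\xi'g}=c\,\kappa_{\xi g}$ for all $g$. By (D3), the Bergman kernels of $X_\xi$ are nonzero, and kernels at distinct points are not proportional. So $\xi'$ is on the orbit of $\xi$, and the frames $\xi'g$ and $\xi g$ of $X_\xi$ have the same base point for every $g$. The two coverings therefore coincide, and then $c=1$.
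\end{proof}

The space $\A(X)$ may also contain measures that give no mass to any orbit. The next lemma distinguishes the orbit summands from these.

\begin{lemma}\label{summand}
Suppose that $\A(X)=E\oplus_1E'$, where $E$ is isometric to $A(Z)$ for a hyperbolic surface $Z$ of infinite area. Then $E=\A_{\xi G}$ for some $\xi\in\pe X$.
\end{lemma}

\begin{proof}
Two measures with $\|m\pm m'\|=\|m\|+\|m'\|$ are mutually singular. Choose a dense sequence $m_j$ in the unit ball of $E$, and put $\lambda=\sum2^{-j}|m_j|$. Elements of $E$ are absolutely continuous with respect to $\lambda$, and elements of $E'$ are singular to $\lambda$. So the projection $\Pi:\A(X)\to E$ sends a measure to its absolutely continuous part.

\medskip
\noindent{\bf Step 1.} Suppose that $\lambda$ gives positive mass to an orbit $W=\xi G$. Restriction to $W$ preserves $E$ and is nonzero on it. Two nonzero elements of $A(Z)$ are never mutually singular, so $E$ has no nontrivial $\oplus_1$-decomposition. Hence $E\subset\A_W$. All nonzero elements of $\A_W=A(X_\xi)$ are mutually absolutely continuous, so $E=\A_W$.

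\medskip
\noindent{\bf Step 2.} Suppose that $\lambda$ vanishes on every orbit. We will contradict the Schur property of $A(Z)$, which says that weakly null sequences tend to zero in norm. This property holds because such a sequence tends to zero pointwise and is weakly compact in $L^1$, so that the Dunford--Pettis and Vitali theorems apply.

Take $m\in E$ with $\|m\|=1$. Choose a continuous function $\psi$ with compact support in $\pe X$ such that $|\psi|\le1$ and $|\int\psi\,dm|>1/2$. Choose $R$ with $\int_{|g|>R}|k|<1/8$. Partition the support of $\psi$ into finitely many Borel sets $W_i\subset N_i^*G_1$, where $N_i$ is a $(2R+3)$-separated transversal.

By Lemma \ref{boxes}(c), there is a continuous projection $N_i^*G_{R+1}\to N_i^*$. The image of $|m|$ under it has no atoms, since the fibers lie in orbits. Take a Rademacher sequence for this image measure, pull it back, and extend it by zero. We get Borel functions $h_{ij}$, $j\ge1$, with $h_{ij}m\to0$ weakly as $j\to\infty$. By the Schur property,
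\begin{equation}\label{null}
m_{ij}=\Pi P^*(h_{ij}m)\to0\quad\text{in norm}.
\end{equation}

There is a Borel set $W_0$ of full $\lambda$-measure such that $m_{ij}=1_{W_0}P^*(h_{ij}m)$ for all $i,j$. Hence
$$\sum_i\int_{W_i}h_{ij}\psi\,dm_{ij}=\sum_i\iint h_{ij}(\xi)h_{ij}(\xi g)\,(1_{W_i\cap W_0}\psi)(\xi g)\,k(g)\,dg\,dm(\xi).$$
If $\xi g\in W_i$ and $|g|\le R$, then $h_{ij}(\xi)h_{ij}(\xi g)=1$. So the right side differs by at most $1/4$ from
$$\int P(1_{W_0}\psi)\,dm=\int1_{W_0}\psi\,dm=\int\psi\,dm .$$
Its modulus is therefore at least $1/4$ for every $j$. This contradicts \eqref{null}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{linear}]
By \eqref{split} and Lemma \ref{summand}, applied to $\Lambda^*$ and to its inverse, $\Lambda^*$ matches the orbit summands of $\A(Y)$ bijectively with those of $\A(X)$. By (D1), on each summand it has the form $c\,\alpha^*$ for a conformal map $\alpha:X_\xi\to Y_\eta$. Composing frames with the maps $\alpha$ defines an equivariant bijection $\theta:\pe X\to\pe Y$. Conformal maps preserve Bergman kernels, so \eqref{form} holds.

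To prove continuity, let $\xi_i\to\xi$ be a net in $\pe X$. Pass to any subnet along which $\theta\xi_i\to\eta\in\partial Y$ and $c(\xi_i)\to c_0$. Apply \eqref{form} at $\xi_ig$ and take the limit. We obtain
$$(\Lambda v)_\eta=c_0\,v_\xi=\frac{c_0}{c(\xi)}\,(\Lambda v)_{\theta\xi}\quad\text{for all }v.$$
Lemma \ref{separate} gives $\eta=\theta\xi$ and $c_0=c(\xi)$. By compactness, $\theta$ and $c$ are continuous. The same argument applies to $\theta^{-1}$.
\end{proof}

\section{\te\ spaces of limit surfaces and proof of Theorem \ref{structure}}

For $\xi\in\partial X$, let $r_\xi:\Hh(X)\to H(\D)$ be the linear map $v\mapsto v_\xi$, and let $J_\xi$ be its kernel. Then $J_\xi$ is a proper subspace exactly when $\xi\in\pe X$. In that case, (A) shows that $r_\xi$ maps $AT(X)$ into $T(X_\xi)$.

We first record the effect of a change of base point. Let $f:X\to X'$ be a quasiconformal homeomorphism. It changes the lengths of closed geodesics by bounded factors, so $X'$ has no short geodesics either. Let $p_i\to\xi$. Choose frames $p_i'$ with $p_i'(0)=f(p_i(0))$, and write $f\circ p_i=p_i'\circ h_i$ with $h_i(0)=0$. Along a subnet, $p_i'\to\xi'$ and $h_i$ converges to a quasiconformal homeomorphism $h$ of $\D$. By the compactness of normalized quasiconformal maps,
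\begin{equation}\label{change}
r_{\xi'}\circ f_*=h_*\circ r_\xi\quad\text{on }AT(X),
\end{equation}
where $h_*$ is the automorphism of $T(\D)$ induced by $h$. So $f_*$ carries the fibers of $r_\xi$ onto the fibers of $r_{\xi'}$. At every point, its derivative carries $J_\xi$ onto $J_{\xi'}$.

\begin{proof}[Proof of Theorem \ref{structure}]
The linear map \eqref{theta} carries $\Omega(X)$ onto $\Omega(Y)$. By Proposition \ref{component}(a), it restricts to a biholomorphic map $AT(X)\to AT(Y)$. By Lemma \ref{separate}, this map determines $\theta$.

Conversely, let $\Phi$ be biholomorphic with $\Phi(0)=0$. By Propositions \ref{component}(b) and \ref{linear}, $d\Phi_0$ has the form \eqref{form}. Then $\Psi=\theta_*^{-1}\circ\Phi$ is an automorphism of $AT(X)$ that fixes $0$, and $d\Psi_0$ is multiplication by $c$. If $c\equiv1$, then Cartan's uniqueness theorem for bounded domains gives $\Psi=\mathrm{id}$. We prove that $c\equiv1$ in four steps. Fix $\xi\in\pe X$.

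\medskip
\noindent{\bf Step 1.} {\em For all $x\in AT(X)$, we have $d\Psi_x(J_\xi)\subset J_\xi$.}

Move $x$ and $\Psi(x)$ to base points by quasiconformal maps. Then \eqref{change} and Propositions \ref{component}(b) and \ref{linear} show that $d\Psi_x(J_\xi)=J_\eta$ for some $\eta$, which may depend on $x$.

Let $\phi\in\A_{\xi G}$ have norm one. The norm of $\phi$ on any $J_\eta$ is either $0$ or $1$. Indeed, if $\xi\in\overline{\eta G}$, then $J_\eta\subset J_\xi$ and the norm is $0$. Otherwise the orbit $\xi G$ misses the closed invariant set $\overline{\eta G}$. Then there is $u\in C(\partial X)$, vanishing on that set, with $|u|\le1$ and $\int u\,d\phi$ as close to $1$ as we wish. We have $Pu\in J_\eta$ and $\|Pu\|\le1$, so the norm is $1$.

Consequently the continuous function $x\mapsto\|\phi\circ d\Psi_x|_{J_\xi}\|$ is, at each point, either zero or at least $\|(d\Psi_x)^{-1}\|^{-1}$. It vanishes at $0$, hence everywhere. Since $A(X_\xi)$ separates the elements of $H(X_\xi)$, Step 1 follows.

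\medskip
\noindent{\bf Step 2.} {\em The fibers of $r_\xi$ in $AT(X)$ are connected.}

By \eqref{change}, it suffices to treat the fiber through $0$. Let $v\in T(X)$ satisfy $v_\xi=0$, and let $\mu$ be the Beltrami coefficient of its Douady--Earle extension. By the naturality and continuity of that extension \cite{DE}, $p^*\mu\to0$ locally uniformly as $p\to\xi$. By \eqref{cont}, the path $[t\mu]$, $0\le t\le1$, lies in the fiber.

Each fiber is open in a translate of $J_\xi$. So Steps 1 and 2 show that $r_\xi\circ\Psi$ is constant on each fiber.

\medskip
\noindent{\bf Step 3.} Call $\xi$ {\em sparse} if $\xi\in N^*$ for a transversal $N=\{p_n\}$ in which the distance from $p_n(0)$ to the other base points tends to infinity. Every transversal contains such a set, so the sparse points are dense in $\pe X$. We show that {\em if $\xi$ is sparse, then $r_\xi$ maps $AT(X)$ onto $T(X_\xi)$, and $r_\xi:\Hh(X)\to H(X_\xi)$ has a bounded linear right inverse.}

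Write each frame of $X$ as $p_ng$ with $|g|$ minimal. This representation is unique almost everywhere. Regard a bounded continuous Beltrami differential $\mu$ on $X_\xi$ as a $\Gamma_\xi$-invariant function on $G$, and define $\tilde\mu(p_ng)=\mu(g)$. The map $\mu\mapsto\tilde\mu$ is linear and does not increase norms.

For $g$ in a compact set and $n$ large, $\tilde\mu(p_ng)=\mu(\gamma g)$ for some $\gamma\in\Gamma_{p_n}$ in a fixed compact set. By Lemma \ref{boxes}(d), $p_n^*\tilde\mu\to\mu$ locally uniformly along $\xi$. Hence $r_\xi(P\tilde v)=v$ for $v\in H(X_\xi)$, and $r_\xi[\tilde\mu]=\B(\mu)$ when $\|\mu\|_\infty<1$. Every point of $T(X_\xi)$ has a continuous representative $\mu$, so both assertions follow.

\medskip
\noindent{\bf Step 4.} Let $\xi$ be sparse. By the previous steps, there is a holomorphic map $\Psi_\xi:T(X_\xi)\to T(X_\xi)$ with $r_\xi\circ\Psi=\Psi_\xi\circ r_\xi$. The same holds for $\Psi^{-1}$, so $\Psi_\xi$ is an automorphism. It fixes $0$, and its derivative there is the scalar $c(\xi)$.

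By (D2), $\Psi_\xi$ is induced by a quasiconformal self-map of $X_\xi$. Since $\Psi_\xi$ fixes $0$, we may take this map to be a conformal automorphism $\alpha$. Then $\alpha$ acts on $H(X_\xi)$ as a scalar, so the Bergman kernels at $z$ and $\alpha(z)$ are proportional for every $z$. By (D3), $\alpha$ is the identity, and hence $c(\xi)=1$. As $c$ is continuous and sparse points are dense, $c\equiv1$.
\end{proof}

\section{Trivial homeomorphisms, short geodesics, and proof of Theorem \ref{rigid}}

\begin{proof}[Proof of Theorem \ref{rigid}{\rm (a)}]
Composing with the map induced by a quasiconformal homeomorphism of $Y$, we may assume that $\Phi(0)=0$. By Theorem \ref{structure}, $\Phi=\theta_*$. If $\pe X$ is empty, both surfaces have finite area and there is nothing to prove.

Fix $\eps>0$ so small that, in both surfaces, $\{\iota<4\eps\}$ is a disjoint union of cusp neighborhoods. Let $N$ be a maximal set of frames in $\{\iota\ge\eps\}\subset\F(X)$ at mutual distances at least $\delta$, where $\delta$ is much smaller than $\eps$. Up to a finite set, $N$ is a finite union of transversals, and $N^*G=\pe X$. Since $\theta$ preserves stabilizers, it preserves $\iota$.

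\medskip
\noindent{\bf Step 1.} {\em There is a map $\tau:N\to\F(Y)$ with $\theta(\omega)=\lim_\omega\tau(p)$ for all $\omega\in N^*$.}

Choose balls $B_0\subset B$ about the identity, with $B_0B_0\subset B$, that are small enough for Lemma \ref{boxes}(b) in both surfaces. The space $N^*$ is compact and totally disconnected. So we can split $N$, up to a finite set, into finitely many transversals $N'$, each of which has $\theta(N'^*)$ inside one box $M^*B_0$ of $\pe Y$. On $N'^*$ write
$$\theta(\omega)=a(\omega)b(\omega),$$
where $a:N'^*\to M^*$ and $b:N'^*\to B_0$ are continuous.

If $a(\omega)=a(\omega')$, then $\omega'\in\omega B$ by equivariance, so $\omega'=\omega$. Thus $a$ is injective. Its image is open, because it is the projection to $M^*$ of the open set $\theta(N'^*B_0)\subset M^*B$. Hence $a$ is a homeomorphism onto a clopen set, which has the form $M'^*$ with $M'\subset M$.

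By (T), $a$ is induced by a bijection $\tilde a$ between cofinite subsets of $N'$ and $M'$. This is the only use of (T). By Tietze's theorem, $b$ is induced by a map $\tilde b:N'\to\overline{B_0}$. Put $\tau(p)=\tilde a(p)\tilde b(p)$, and define $\tau$ arbitrarily on the finitely many remaining frames.

\medskip
\noindent{\bf Step 2.} {\em For each $R$, as $p\to\infty$ in $N$,}
\begin{equation}\label{equiv}
\sup\{\operatorname{dist}(\tau(pg),\tau(p)g):g\in G_R,\ pg\in N\}\to0 .
\end{equation}

Take $p_n\to\infty$ and $g_n\to g$ with $p_ng_n\in N$. By the equivariance of $\theta$, the sequences $\tau(p_ng_n)$ and $\tau(p_n)g_n$ have the same limit in $\partial Y$ along every free ultrafilter. Both tend to infinity. If their distances stayed above a positive constant, then along a subsequence they would form two sets at positive distance from each other. A function in $\U(Y)$ would separate these sets, which is impossible.

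\medskip
\noindent{\bf Step 3.} {\em Construction of the map at infinity.}

In this step, $o(1)$ refers to frames and cusps that tend to infinity in $\overline X$. For $p\in N$, let $f_p=\tau(p)\circ p^{-1}$ on the disk of radius $\eps/2$ about $p(0)$. For all but finitely many $p$, this is an isometric embedding. By \eqref{equiv}, these maps are $o(1)$-close in $C^1$ on their overlaps.

Let $\mathcal C$ be a component of $\{\iota<2\eps\}$ in $X$, and take $p\in N$ with $p(0)\in\mathcal C$. The groups $\Gamma_p$ and $\Gamma_{\tau(p)}$ have the same limit along any free ultrafilter. So, apart from finitely many $\mathcal C$, there is an isometry $f_{\mathcal C}$ from $\mathcal C$ onto a cusp neighborhood in $Y$ that is $o(1)$-close to $f_p$. By \eqref{equiv}, it is $o(1)$-close to every $f_q$ on their common domain.

Average the maps $f_p$ and $f_{\mathcal C}$ by the Riemannian center of mass, using a partition of unity with bounded gradients and bounded multiplicity. The result is a smooth map $f$ on a neighborhood of infinity. It is $o(1)$-close in $C^1$ to each $f_p$ and each $f_{\mathcal C}$. In particular, it is injective on disks of a fixed radius about the points $p(0)$ and on the cusps.

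The same construction for $\theta^{-1}$ gives a map $f'$. By the argument of Step 2, $f'\circ f$ and $f\circ f'$ move points by $o(1)$. It follows that $f$ is injective near infinity, and that its image contains a neighborhood of infinity. Hence $f$ restricts to a quasiconformal map at infinity.

\medskip
\noindent{\bf Step 4.} {\em We have $\theta_*[\mu]=[f_*\mu]$ for all $\mu\in M(X)$.}

Write $f\circ p=\tau(p)\circ h_p$, with $h_p(0)$ close to $0$. As $p\to\infty$ in $N$, the lifts $h_p$ are defined on disks that exhaust $\D$, and they converge to the identity. Let $w_p$ and $w_p'$ be the normalized quasiconformal self-maps of $\D$ with coefficients $p^*\mu$ and $\tau(p)^*f_*\mu$. Then $w_p'\circ h_p\circ w_p^{-1}$ is conformal where it is defined. So the limits of $w_p$ and $w_p'$ along any $\omega\in N^*$ differ by a M\"obius map. This means that $[\mu]_\omega=[f_*\mu]_{\theta\omega}$. Since $N^*G=\pe X$, Step 4 follows.
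\end{proof}

We will use one consequence of the Schwarz lemma for quasiregular maps, applied to lifts. If a $K$-quasiconformal map $f$ into a hyperbolic surface is defined on the ball of radius $2$ about $x$, then
\begin{equation}\label{coarse}
d(f(x),f(x'))\le C(K)\quad\text{whenever }d(x,x')\le1 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{rigid}{\rm (b)}]
Choose short simple closed geodesics $\gamma_n$ whose lengths satisfy $\ell_{n+1}/\ell_n\to0$. Their standard collars $\mathcal C_n$ are disjoint and have widths that tend to infinity. Let $p_n$ be a frame that maps the real diameter onto $\gamma_n$, and put $N=\{p_n\}$. The elements of $H(\D)$ that are invariant under all translations along this diameter are the multiples of
$$e(z)=\frac{(1-|z|^2)^2}{(1-\bar z^2)^2},\qquad|e(z)|=\cosh^{-2}d\big(z,(-1,1)\big).$$
Let $e_n$ be the differential on $\mathcal C_n$ induced by $e$ through $p_n$, extended by zero. Let $\sigma$ be the permutation that exchanges $2j-1$ and $2j$ for every $j$. Define a bounded linear operator on $H(X)$ by
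$$\Lambda v=v+P\sum_n\big(v(p_{\sigma(n)})-v(p_n)\big)e_n .$$

For $\omega\in N^*$, the limit $v_\omega$ is invariant under all those translations. So $v_\omega=v(\omega)e$, and hence $(\Lambda v)_\omega=v_{\sigma\omega}$. If $\xi\notin N^*G$, then the distance from $p(0)$ to $\bigcup\gamma_n$ tends to infinity as $p\to\xi$. Hence $(\Lambda v)_\xi=v_\xi$. Thus $\Lambda$ induces an involution of $\Hh(X)$ that preserves $\Omega(X)$. By Proposition \ref{component}(a), it is an automorphism of $AT(X)$.

Suppose that it is induced by a quasiconformal map at infinity $f$. Put $\mu=\frac12\sum_{n\text{ even}}e_n$. Along odd $n$, the limit of $[f_*\mu]=\Lambda[\mu]$ is $\frac12e$, while $[f_*0]=0$. On the other hand, $|f_*\mu-f_*0|\le C|\mu|\circ f^{-1}$, and $|\mu|$ tends to zero with the distance from the even geodesics. By \eqref{cont} and \eqref{coarse}, for large odd $n$ the point $f^{-1}(p_n(0))$ must lie within a bounded distance of some $\gamma_m$ with $m=m(n)$ even. Note that $m(n)\to\infty$.

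By \eqref{coarse}, $f$ maps the $1$-neighborhood of $\gamma_m$ into a neighborhood of $\gamma_n$ of bounded radius. The latter is an annulus of modulus $O(1/\ell_n)$. The image is essential in it, since otherwise $\gamma_m$ would bound a disk. The $1$-neighborhood has modulus at least $c/\ell_m$, so $\ell_n\le C\ell_m$. Applying the same argument to $f^{-1}$ gives $\ell_m\le C\ell_n$. As $m\ne n$, this is impossible for large $n$.
\end{proof}

\section{The continuum hypothesis and proof of Theorem \ref{flexible}}

Let $\Gamma\subset G$ be a torsion free cocompact lattice. A transitive action of $\Gamma$ on a countably infinite set $V$ defines a cover $X_V$ of $\D/\Gamma$, with $\F(X_V)=\Gamma\backslash(V\times G)$. By cocompactness, $\U(X_V)$ is the algebra of continuous equivariant maps $G\to\ell^\infty(V)=C(\beta V)$. Hence
\begin{equation}\label{susp}
\pe X_V=\partial X_V=\Gamma\backslash(V^*\times G).
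\end{equation}
A $\Gamma$-equivariant homeomorphism $V^*\to V'^*$ therefore gives an isomorphism $\pe X_V\to\pe X_{V'}$, and distinct homeomorphisms give distinct isomorphisms. By Stone duality, such homeomorphisms correspond to equivariant isomorphisms between the Boolean algebras $\mathcal P(V)/\mathrm{Fin}$ and $\mathcal P(V')/\mathrm{Fin}$ of subsets modulo finite sets.

Let $I=\bigsqcup I_n$ and $I'=\bigsqcup I_n'$ be disjoint unions of finite ordered blocks, with $|I_n|=n!$. Assume either that $|I_n'|=n!$ for all $n$, or that $|I'_n|=(2n)!$ for all $n$. For a subset $E$ of $I$ or $I'$, let $s(E)$ be the set of successors, within their blocks, of the points of $E$. For $\Sigma\subset\N$, let $\mathrm{first}(\Sigma)$ and $\mathrm{last}(\Sigma)$ be the sets of first and last points of the blocks with index in $\Sigma$.

\begin{lemma}\label{CH}
Assume {\rm CH}. There are $2^{\aleph_1}$ isomorphisms $\mathcal P(I)/\mathrm{Fin}\to\mathcal P(I')/\mathrm{Fin}$ that commute with $s$ and preserve $\mathrm{first}(\Sigma)$ and $\mathrm{last}(\Sigma)$ for every $\Sigma\subset\N$.
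\end{lemma}

\begin{proof}
Let $\mathcal M_n$ be the Boolean algebra $\mathcal P(I_n)$, with the operation $s$ and with constants for the first and last singletons. Define $\mathcal M_n'$ in the same way. Subsets of $I$ are then the elements of $\prod\mathcal M_n$.

Let $\mathbf x$ and $\mathbf x'$ be families in $\prod\mathcal M_n$ and $\prod\mathcal M_n'$ with the same countable index set. Write $\mathbf x\equiv\mathbf x'$ if, for each first order formula $\varphi$,
$$\mathcal M_n\models\varphi(\mathbf x_n)\iff\mathcal M_n'\models\varphi(\mathbf x_n')\quad\text{for all but finitely many }n .$$
This relation is preserved by countable increasing unions. It has three further properties.

(i) {\em The empty families are equivalent.} A sentence about $\mathcal M_n$ is a monadic second order sentence about a finite chain. By B\"uchi's theorem \cite{Bu}, the set of lengths of the chains that satisfy it is ultimately periodic. For large $n$, both $n!$ and $(2n)!$ are large multiples of the period.

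(ii) {\em If $\mathbf x\equiv\mathbf x'$, then for each $y$ there is $y'$ with $(\mathbf x,y)\equiv(\mathbf x',y')$, and symmetrically.} List as $\varphi_1,\varphi_2,\dots$ the formulas in one free variable with parameters from the family. For each $j$, the existence of an element with a prescribed pattern of truth values for $\varphi_1,\dots,\varphi_j$ is itself a formula. There are finitely many patterns. So there is $n_j$ such that, for $n\ge n_j$, the same patterns occur in $\mathcal M_n$ and in $\mathcal M_n'$. Take the $n_j$ increasing. For $n_j\le n<n_{j+1}$, choose $y_n'$ with the pattern of $y_n$.

(iii) {\em If $\mathbf x\equiv\mathbf x'$, there are $y,y',y''$ with $(\mathbf x,y)\equiv(\mathbf x',y')$, $(\mathbf x,y)\equiv(\mathbf x',y'')$, and $y_n'\ne y_n''$ for all large $n$.} Take $n_j$ so large that $\mathcal M_n'$ has more than $2^j$ elements for $n\ge n_j$. For $n_j\le n<n_{j+1}$, choose distinct $y_n',y_n''$ with the same pattern. Then find $y$ by (ii).

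Under CH, both products can be listed in order type $\omega_1$. Start from (i). At stage $\alpha$, use (ii) to add the $\alpha$-th element of each list, and then add one of the two pairs given by (iii). Each of the $2^{\aleph_1}$ sequences of choices produces a correspondence between the two products that preserves the truth value of each formula at all but finitely many coordinates.

Such a correspondence induces an isomorphism modulo finite sets that commutes with $s$. Each coordinate of $\mathrm{first}(\Sigma)$ or $\mathrm{last}(\Sigma)$ is either empty or one of the constants, so these sets are preserved. By (iii), different sequences of choices give different isomorphisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flexible}]
(a) Here $V=\Z$, and $\Gamma$ acts by translations. Cut the positive integers into consecutive blocks $I_n=I_n'$ of length $n!$. Extend each automorphism from Lemma \ref{CH} by the identity on the other integers. The unit translation acts as $s$ inside the blocks, and it sends $\mathrm{last}(\Sigma)$ to $\mathrm{first}(\Sigma+1)$. So it commutes with the extended automorphism.

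By \eqref{susp} and Theorem \ref{structure}, we obtain $2^{\aleph_1}=2^{2^{\aleph_0}}$ automorphisms of $AT(X)$. There are no more, since $AT(X)$ has cardinality $2^{\aleph_0}$. A geometric automorphism is determined by a continuous map from an open subset of $X$ to $X$, and there are only $2^{\aleph_0}$ such maps.

(b) Apply Lemma \ref{CH} to the blocks that define $X_1$ and $X_2$, and extend the isomorphism by the identity on $\Z$. It clearly commutes with $a$. The generator $b$ acts as $s$ inside the blocks. It sends $\{n!:n\in\Sigma\}$ to $\mathrm{first}(\Sigma)$, and it sends $\mathrm{last}(\Sigma)$ to $\{n!:n\in\Sigma\}$. So the isomorphism commutes with $b$ as well. By \eqref{susp} and Theorem \ref{structure}, $AT(X_1)$ and $AT(X_2)$ are biholomorphic.

The rest of the proof does not use CH. The two surfaces have no punctures. By \eqref{coarse}, a quasiconformal map at infinity from $X_1$ to $X_2$ would give a quasi-isometry between them, and hence between the Schreier graphs of the two actions. In the first graph, the ball of radius $R$ about $0$ has at most
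$$2R+1+\sum_{n!\le R}n!\le4R+1$$
vertices. In the second graph, take $R=(2n)!$. The cycles attached at $m!$, for $n\le m\le2n$, all have length greater than $R$. So the ball of radius $2R$ about $0$ has at least $nR$ vertices. The first graph thus has linear growth and the second does not. Linear growth is a quasi-isometry invariant of graphs of bounded degree, so no such map exists.
\end{proof}

\begin{remark}
Theorem \ref{flexible} shows that (T) cannot be removed from Theorem \ref{rigid}(a) in general. It does not show that an extra axiom is needed for every surface, and the construction does not apply to the disk. For surfaces with short geodesics, we have proved that non-geometric automorphisms exist, but we have not classified them.
\end{remark}

\end{document}
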